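\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\alg}{\mathrm{alg}}

\begin{document}

\title[Euler polyhedra and real algebraic sets]{Two-dimensional Euler polyhedra are isotopic to real algebraic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A polyhedron is called Euler if the link of each of its points has even Euler characteristic. Real algebraic sets are Euler, and every Euler polyhedron of dimension at most two is known to be homeomorphic to a real algebraic set. We prove that the embedding can be prescribed as well: for $n\geq3$, every such polyhedron in $\R^n$ is ambient isotopic to an algebraic subset of $\R^n$. This determines the embedded topological types of real algebraic surfaces with arbitrary singularities. For polyhedra in a compact nonsingular real algebraic threefold we show that the only further obstructions are two homology classes.
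\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A classical theorem of Sullivan states that the link of a point in a real algebraic set has even Euler characteristic \cite{sullivan}. A polyhedron with this property at every point is called an \emph{Euler polyhedron}. Benedetti and Ded\`o \cite{BD} and Akbulut and King \cite{AKens} proved a converse: every compact Euler polyhedron of dimension at most two is homeomorphic to a real algebraic set.

This result concerns the polyhedron as an abstract space. The \emph{ambient problem} asks whether a given polyhedron $X\subset\R^n$ can be moved onto an algebraic subset of the same $\R^n$, see the survey \cite{akbulut}. We say that two subsets of a manifold are \emph{isotopic} if an ambient isotopy through homeomorphisms takes one to the other. The ambient problem has obstructions of its own. Coste and Kurdyka showed that a certain three-dimensional polyhedron in $\R^4$, which is homeomorphic to an algebraic set, is not isotopic to one \cite{CK}, \cite[Theorem 4]{akbulut}.

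For surfaces, the positive results that we know of restrict the singularities. Smooth surfaces in $\R^3$ were treated by Seifert \cite{seifert}, and smooth submanifolds of higher codimension by Akbulut and King \cite{AKapprox} and by Benoist \cite{benoist}. Akbulut and King realized the cone over any knot in $S^3$ as an isolated singular point of an algebraic surface \cite{AKknots}. The closest result to ours is their theorem that immersed surfaces in a nonsingular threefold with algebraic homology are isotopic to algebraic subsets \cite{AKimm}. In this paper we solve the ambient problem for all polyhedra of dimension at most two.

\begin{theorem}\label{thm:main}
Let $n\geq3$ and let $X\subset\R^n$ be a compact polyhedron of dimension at most two. Then $X$ is isotopic to an algebraic subset of $\R^n$ if and only if it is Euler.
\end{theorem}

Thus $X$ is isotopic to an algebraic set as soon as it is homeomorphic to one, and the example of Coste and Kurdyka shows that the bound on the dimension is sharp. The substance of the theorem lies in the cases $n=3,4,5$, since for larger $n$ the embedding is unique up to isotopy.

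For $n=3$ we can replace Euclidean space by any compact threefold. An Euler polyhedron $X$ of dimension at most two carries two cycles modulo $2$. One is the sum of its triangles, whose class we denote by $[X]$. The other is the sum $\Gamma(X)$ of those edges of $X$ for which the number of adjacent triangles is divisible by four (zero included).

\begin{theorem}\label{thm:three}
Let $V$ be a compact nonsingular real algebraic set of dimension three and let $X\subset V$ be a polyhedron of dimension at most two. Then $X$ is isotopic to an algebraic subset of $V$ if and only if $X$ is Euler and the classes $[X]\in H_2(V;\mathbb{Z}/2)$ and $[\Gamma(X)]\in H_1(V;\mathbb{Z}/2)$ are algebraic.
\end{theorem}

In $S^3$ and in $\RP^3$ all homology classes are algebraic, so that Sullivan's condition is the only one. The two theorems also cover unbounded sets, germs and analytic sets. In the following statements $n\geq 3$.

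\begin{corollary}\label{cor:closed}
Let $X\subset\R^n$ be a closed set such that $X\cup\{\infty\}$ is a polyhedron of dimension at most two in $S^n$. Then $X$ is isotopic to an algebraic subset of $\R^n$ if and only if $X\cup\{\infty\}$ is Euler.
\end{corollary}

\begin{corollary}\label{cor:germ}
Let $G\subset S^{n-1}$ be a finite graph with geodesic edges. The germ of the cone over $G$ is ambient homeomorphic to the germ of an algebraic subset of $\R^n$ if and only if $\chi(G)$ and all valences of $G$ are even.
\end{corollary}

\begin{corollary}\label{cor:analytic}
Every compact real analytic subset of $\R^n$ of dimension at most two is mapped onto an algebraic set by a homeomorphism of $\R^n$.
\end{corollary}

These statements are topological. The algebraic sets that we construct may be singular at points where $X$ is a manifold, and we obtain no bound on their degree.

We follow the general scheme of Akbulut and King \cite{AKimm,AKbook}: blow up, approximate a smooth surface and blow down. The difficulty is at the vertices. A smooth surface that crosses the exceptional divisor of a point transversally blows down to a cone whose link is antipodally symmetric, while the links of $X$ have no symmetry. We show that every link is obtained from a symmetric singular curve by resolving antipodal singularities in opposite ways. Bode \cite{bode} uses resolutions of this kind, given by a perturbation of the opposite parity, for singular braids.

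Section~\ref{sec:back} collects known results, proves the necessity of the conditions and defines the class of smooth surfaces that we work with. Section~\ref{sec:switch} treats the link of a single vertex. In Section~\ref{sec:resolve} we use this to present $X$ as the blow-down of a smooth surface, and in Section~\ref{sec:stable} we show that this surface may be perturbed. Theorem~\ref{thm:three} is proved in Section~\ref{sec:three}, and Theorem~\ref{thm:main} and the corollaries in Section~\ref{sec:main}.

\section{Background}\label{sec:back}

All homology groups have coefficients in $\mathbb{Z}/2$. For algebraic sets, regular maps and algebraic vector bundles we use the terminology of \cite{BCR}. In particular, projective spaces and blow-ups are regarded as algebraic sets.

\subsection{Euler polyhedra}

A \emph{polyhedron} in a smooth manifold is a finite subcomplex of a smooth triangulation. Let $X$ be an Euler polyhedron of dimension at most two. If an edge $e$ lies in $j$ triangles of $X$, then the link of an interior point of $e$ has Euler characteristic $2-j$. Hence $j=2m(e)$ is even. At a vertex $v$ we have
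\begin{equation}\label{eq:vertex}
\chi(\operatorname{lk}(v,X))=\sum_{e\ni v}\bigl(1-m(e)\bigr),
\end{equation}
so the number of edges at $v$ with $m(e)$ even is even. This shows that the two chains defined in Section~\ref{sec:intro} are cycles. Up to finitely many points, $\Gamma(X)$ is the set of points whose link has Euler characteristic $2$ modulo $4$. The Euler characteristic of a link is determined by local homology. Being Euler, the class $[X]$ and the class $[\Gamma(X)]$ are therefore invariant under isotopy.

A homology class of a compact nonsingular algebraic set is \emph{algebraic} if it is a sum of fundamental classes of algebraic subsets \cite[Section 11.3]{BCR}.

\begin{lemma}\label{lem:necessary}
The conditions in Theorems~\ref{thm:main} and~\ref{thm:three} are necessary.
\end{lemma}

\begin{proof}
Let $Y$ be a compact algebraic set of dimension at most two, with a semialgebraic triangulation. It is Euler by \cite{sullivan}, and $[Y]$ is its fundamental class, or zero if $\dim Y<2$. By \cite{CK} (see also \cite[Theorem 1.4]{MP}), the Euler characteristic of the link in $Y$ is constant modulo $4$ on each irreducible algebraic curve in $Y$, apart from finitely many points. Every irreducible component of the Zariski closure of $\Gamma(Y)$ is such a curve and meets $\Gamma(Y)$ in an infinite set. Thus $\Gamma(Y)$ differs from its Zariski closure by a finite set, and $[\Gamma(Y)]$ is algebraic.
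\end{proof}

\subsection{Algebraic approximation}

Approximation always refers to the $C^\infty$ topology. We use the following two theorems, in which $W$ is a compact nonsingular algebraic set.

\begin{theorem}[{\cite[Theorem 1.1]{BK}, \cite[Theorem 6.8]{BW}}]\label{thm:curves}
If $\dim W\geq3$, then every closed smooth curve in $W$, connected or not, whose homology class is algebraic can be approximated by nonsingular algebraic curves in $W$.
\end{theorem}

\begin{theorem}[{\cite[Proposition 0.2]{AKihes}, \cite[Proposition 4.1]{BT}}]\label{thm:maps}
Let $N$ be a closed smooth manifold and let $j:N\to W$ be a smooth map that is unoriented bordant to a regular map from a compact nonsingular algebraic set. Then there are a nonsingular algebraic set $N'$, a diffeomorphism $\sigma:N\to N'$ and a regular map $\varphi:N'\to W$ such that $\varphi\circ\sigma$ is as close to $j$ as we wish.
\end{theorem}

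\subsection{Blow-ups and good surfaces}

Let $V$ be a smooth manifold of dimension $n\geq3$. Let $V_1$ be its projective blow-up at a finite set $Q$, and let $C_1\subset V_1$ be a closed smooth curve that is transverse to the exceptional divisor. We call $(Q,C_1)$ a \emph{frame}.

Let $M$ be the blow-up of $V_1$ along $C_1$ and let $\pi:M\to V$ be the projection. We write $D=\pi^{-1}(Q)$, and $E$ for the preimage of $C_1$. The fibers of $E\to C_1$ are copies of $\RP^{n-2}$, which we call \emph{meridians}. If $C\subset V$ denotes the union of $Q$ and the image of $C_1$, then $\pi$ maps $M\setminus(D\cup E)$ diffeomorphically onto $V\setminus C$.

\begin{definition}\label{def:good}
Let $Z\subset M$ be a closed smooth surface.
\begin{enumerate}
\item A point of $Z$ is \emph{ordinary} if it lies outside $D\cup E$, or if it lies in $D\setminus E$ and $Z$ is transverse to $D$ there, or if it lies in $E$ and $Z$ is transverse to the meridian there.
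\item A \emph{special point} is the origin of a chart $(u,w,z,t)\in\R\times\R\times\R^{n-3}\times\R$ in which
\[
D=\{t=0\},\qquad Z=\{t=u^2-w^2,\ z=0\}.
\]
We require that either the chart misses $E$, or $E=\{w=0\}$ and the meridians are the level sets of $t|_E$.
\item Let $n=3$, and let $(y_1,y_2,t)$ be a chart of $V_1$ in which $C_1$ is the $t$-axis and the exceptional divisor is $\{t=0\}$. The meridian over the origin is a \emph{special circle} if, near this meridian, $Z$ is the full preimage of $\{t=y_1\}$.
\end{enumerate}
We call $Z$ \emph{good} if each of its points is ordinary, is special, or lies on a special circle. The \emph{blow-down} of $Z$ is the set $X(Z)=\pi(Z)\cup C$.
\end{definition}

In the charts of (2) and (3) all other points of $Z$ are ordinary. A good surface thus has only finitely many special points and circles.

\begin{example}
Blow up the $t$-axis in $\R^3$ by $(y_1,y_2)=(w,uw)$. The surface $y_2^2=y_1^4+ty_1^2$ has the strict transform $t=u^2-w^2$. For $t>0$ two of its sheets cross along the axis, and for $t<0$ no sheet meets the axis. In this way special points on $E$ allow the number of sheets to change along $C_1$.
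\end{example}

\section{Switches}\label{sec:switch}

Let $P\subset S^{n-1}$ be a finite set with $P=-P$, and let $\widetilde S$ be the blow-up of $S^{n-1}$ at $P$, with exceptional divisors $E_p$, $p\in P$. The antipodal map lifts to a free involution $\iota$ of $\widetilde S$. Consider the origin of the open unit ball together with the diameters that end in $P$. Blowing up the origin and then the diameters gives
\begin{equation}\label{eq:local}
\bigl(\widetilde S\times(-1,1)\bigr)\big/\bigl((x,t)\sim(\iota x,-t)\bigr),
\end{equation}
where $D=\{t=0\}$ and the meridians are the sets $E_p\times\{t\}$.

A closed smooth one-dimensional submanifold $\gamma\subset\widetilde S$, possibly empty, is \emph{admissible} if it is transverse to every $E_p$. An \emph{admissible isotopy} is a smooth isotopy through admissible curves. It preserves the numbers $m(p)=\#(\gamma\cap E_p)$.

\begin{definition}
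A \emph{switch} is a compact region $\Delta\subset\widetilde S$ with a function $\phi$ of one of the following types.
\begin{itemize}
\item[(I)] $\Delta$ is a ball with coordinates $(u,w,z)$ that misses all $E_p$, and $\phi=u^2-w^2$.
\item[(II)] $\Delta$ is a ball with coordinates $(u,w,z)$ that meets $\bigcup_p E_p$ in $\{w=0\}$, and $\phi=u^2-w^2$.
\item[(III)] $n=3$, $\Delta$ is the preimage of a small disk with coordinates $(y_1,y_2)$ centered at some $p\in P$, and $\phi=y_1$.
\end{itemize}
Let $\beta\geq 0$ be a bump function supported in the interior of $\Delta$ and equal to $1$ near the origin, or near $E_p$ in type (III). The two \emph{positions} of the switch are the curves $\{\phi=t\beta,\ z=0\}$ for small $t>0$ and for small $t<0$. For $n=3$ the equation $z=0$ is omitted.
\end{definition}

The two positions agree near $\partial\Delta$, and we consider them up to admissible isotopy supported in the interior of $\Delta$. In types (I) and (II) they differ by a band move. In type (II) the core of the band is an arc in $E_p$, and the move removes the two intersection points with $E_p$ at its ends. In type (III) a strand passes on one side of $p$ or on the other.

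We call an admissible curve $\gamma$ \emph{balanced} if there are finitely many switches $\Delta_i$ with the following properties. The sets $\Delta_i$ and $\iota\Delta_i$ are all pairwise disjoint, $\gamma=\iota\gamma$ outside their union, and in each $\Delta_i$ the curves $\gamma$ and $\iota\gamma$ are the two positions of the switch.

\begin{lemma}\label{lem:balanced}
Let $\gamma$ be an admissible curve with $m(p)\equiv m(-p)\pmod 2$ for all $p\in P$. Then $\gamma$ is admissibly isotopic to a balanced curve.
\end{lemma}

\begin{proof}
We may assume that $\gamma\neq\emptyset$. Let $U_p$ be the preimage of a small round ball around $p$, with $U_{-p}=\iota U_p$. Let $\Omega$ be the closure of the complement of all $U_p$. It is connected. After an admissible isotopy, $\gamma\cap U_p$ consists of $m(p)$ diameters of a two-dimensional disk through $p$, and the disks at $p$ and $-p$ are antipodal.

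If $n=3$, the image of $\gamma$ in $S^2$ is a cycle modulo $2$. We can therefore color its complement black and white so that the color changes across $\gamma$. The coloring is carried along by all isotopies. Statements about colors are to be ignored if $n\geq4$.

\textbf{Step 1: balancing $\gamma$ in the sets $U_p$.} We will also arrange that $x$ and $\iota x$ have the same color for all $x\in\partial\Omega\setminus\gamma$.

Every point of $\partial\Omega\setminus\gamma$ can be joined to $\gamma$ by an arc in $\Omega$ whose interior misses $\gamma$. Pushing a finger of $\gamma$ along this arc, we can create a \emph{cap} at that point, that is, a boundary-parallel arc in some $U_p$ that misses $E_p$. The region that it cuts off has the color opposite to that of its surroundings. We treat the pairs $\{p,-p\}$ one after the other, with the notation chosen so that $m(p)-m(-p)=2k\geq0$.

Suppose first that $m(p)>0$. The points of $\gamma\cap E_p$ lie on a projective line in $E_p$. Choose $k$ disjoint arcs on this line, each of which joins two consecutive points. Band moves along these arcs take place in switches of type (II). They turn $\gamma\cap U_p$ into a curve $\delta$ that consists of $m(-p)$ diameters and $2k$ caps. We leave $\gamma\cap U_p$ unchanged and make $\gamma\cap U_{-p}$ equal to $\iota\delta$. For this we rotate the diameters at $-p$ into the right place, by an isotopy supported near $U_{-p}$, and then create the caps.

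The colors can be matched as follows. If $m(-p)>0$, the sectors between the diameters at $-p$ alternate in color. Rotating the diameters by one more sector exchanges the colors, so one of the two choices is correct. If $m(-p)=0$, then $m(p)=2k$ is even and opposite sectors at $p$ have the same color. The $2k$ arcs of $E_p\setminus\gamma$ are then alternately black and white. We use the $k$ arcs whose color is not that of $-p$. After the band moves, the region outside the caps has the color of $-p$, as required.

Suppose now that $m(p)=m(-p)=0$. There is nothing to do unless $n=3$ and the points $p$ and $-p$ have different colors. In that case we regard $U_p$ as a switch of type (III). We create one cap in $U_p$ and one in $U_{-p}$ such that, for a small $t>0$,
\[
\gamma\cap U_p=\{y_1=t\beta\},\qquad \iota\gamma\cap U_p=\{y_1=-t\beta\}.
\]
For both curves, the half $\{y_1<0\}$ of $\partial U_p$ has the color of $p$ and the other half has the color of $-p$.

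\textbf{Step 2: a spanning surface.} We may now assume that $\gamma$ is an $\iota$-invariant product in an invariant collar of $\partial\Omega$ in $\Omega$. We construct a compact surface $B\subset\Omega$ whose boundary outside $\partial\Omega$ is $\gamma\cap\Omega$, each of whose components meets $\gamma$, and whose intersection $A$ with the collar is an $\iota$-invariant product.

If $n=3$, we take the closure of the black part of $\Omega$. The set $A$ is invariant by Step 1. Each component of $B$ meets $\gamma$ because $\Omega$ is connected.

If $n\geq4$, each component of $\partial\Omega$ contains an even number of points of $\gamma$. Join them in pairs by an $\iota$-invariant system $a$ of disjoint arcs in $\partial\Omega$. We have to span the closed curve $(\gamma\cap\Omega)\cup a$ in the simply connected manifold $\Omega$. For $n\geq5$ we use disks in general position, and for $n=5$ we replace a neighborhood of each double point by an annulus.

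For $n=4$, let $\Omega'$ be the complement in $\Omega$ of an open tube around $\gamma$. The arcs $a$ and parallel copies of the components of $\gamma\cap\Omega$ form a closed curve in $\partial\Omega'$. The group $H_1(\Omega')$ is generated by small circles around these components. After adding twists to the parallel copies, the curve is therefore null-homologous in $\Omega'$. It then bounds a properly embedded surface, which we extend across the tube. In all cases we discard closed components and make $B$ a product in the collar.

\textbf{Step 3: balancing $\gamma$ in $\Omega$.} All isotopies in this step fix the collar. Since each component of $B$ meets $\gamma$, the surface $B$ is obtained from $A$ by attaching handles of index $0$ and $1$. Thus $B$ is a regular neighborhood of $A\cup K$, where $K\subset B$ is a finite graph that meets the collar only in endpoints on the inner side of $A$.

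After a small isotopy there are an $\iota$-invariant graph $K^*\supset K$ and an $\iota$-invariant surface $B^*\subset\Omega$ such that
\begin{itemize}
\item $A\cup K^*$ is connected,
\item $B^*$ is a thickening of $A\cup K^*$ that meets the collar in $A$,
\item $B^*$ contains a neighborhood of $A\cup K$ in $B$.
\end{itemize}
Indeed, since $\iota$ is free, we can put $K$ and $\iota K$ in general position and add antipodal pairs of connecting arcs in general position. If $n=3$, we regard all crossings as vertices and take for $B^*$ an invariant regular neighborhood in $\Omega$. If $n\geq4$, there are no crossings. We then take for $B^*$ the union of a thin neighborhood of $A\cup K$ in $B$, its image under $\iota$, and antipodal pairs of thin bands along the connecting arcs.

Subdivide $K^*$ equivariantly so that it has no loops. Then no edge is mapped to itself by $\iota$. Choose a spanning tree $T$ of the connected graph $(A\cup K^*)/(A\cup K)$. For every edge $e$ of $K^*$ that lies neither in $K$ nor in $T$, cut $B^*$ by removing a small piece of the band at the middle of $e$. If both $e$ and $\iota e$ are cut, we make the two cuts antipodal.

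The resulting surface $B'$ is a thickening of $A\cup K$ with some trees attached. So both $B'$ and $B$ can be shrunk within themselves to the same small regular neighborhood of $A\cup K$. Their boundaries are therefore isotopic, and we may replace $B$ by $B'$. Now $\gamma$ and $\iota\gamma$ differ in $\Omega$ only at the middle of those edges $e$ for which exactly one of $e$ and $\iota e$ is cut. There they differ by a band move, so they are the two positions of a switch of type (I). Taking one such switch for each of these pairs $\{e,\iota e\}$ shows that $\gamma$ is balanced.
\end{proof}

\begin{lemma}\label{lem:vertex}
Let $\gamma$ be as in Lemma~\ref{lem:balanced}. For some $\varepsilon>0$ there is a properly embedded smooth surface $Z_0\subset\widetilde S\times(-\varepsilon,\varepsilon)$, invariant under $(x,t)\mapsto(\iota x,-t)$, with the following properties. Its slices for $0<t<\varepsilon$ form a smooth family of admissible curves that are admissibly isotopic to $\gamma$. Each point of its image in \eqref{eq:local} is ordinary, is special, or lies on a special circle.
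\end{lemma}

\begin{proof}
We may assume that $\gamma$ is balanced. Outside the sets $\Delta_i$ and $\iota\Delta_i$ we let $Z_0$ be $\gamma\times(-\varepsilon,\varepsilon)$. Over $\Delta_i$ we define it by
\[
\phi=\pm t\beta,\qquad z=0,
\]
with the sign chosen so that $t>0$ gives the position of $\gamma$. Over $\iota\Delta_i$ we define it by invariance. The slice over $\iota\Delta_i$ at $t>0$ is the image under $\iota$ of the slice over $\Delta_i$ at $-t$. The latter is the position of $\iota\gamma$, so the former is $\gamma\cap\iota\Delta_i$ up to admissible isotopy.

Where $\beta=1$ we obtain the models of Definition~\ref{def:good}, possibly after replacing $t$ by $-t$. Everywhere else the slice at $t=0$ is cut out transversally and is transverse to the $E_p$. For small $\varepsilon$ all remaining points are therefore ordinary.
\end{proof}

\section{Euler polyhedra as blow-downs}\label{sec:resolve}

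\begin{lemma}\label{lem:resolve}
Let $X$ be an Euler polyhedron of dimension at most two in a smooth manifold $V$ of dimension $n\geq3$. Then there are a frame $(Q,C_1)$ and a good surface $Z$ such that a compactly supported isotopy takes $X$ to $X(Z)$.

Furthermore, $C_1$ is a disjoint union of closed curves $C^{\mathrm{ev}}$ and $C^{\mathrm{odd}}$ whose images in $H_1(V)$ are $[\Gamma(X)]$ and $0$, respectively. A meridian outside $D$ meets $Z$ in an even number of points if it lies over $C^{\mathrm{ev}}$, and in an odd number if it lies over $C^{\mathrm{odd}}$.
\end{lemma}

\begin{proof}
The simplices of $X$ form a Whitney stratification. We can thus choose small disjoint smooth balls $B_v$ around the vertices such that $\partial B_v$ is transverse to all simplices and $(B_v,X\cap B_v)$ is a cone. By this we mean that the pair is homeomorphic, relative to the boundary, to the cone over $(\partial B_v,X\cap\partial B_v)$. Let $W$ be the complement of the interiors of the balls. Every isotopy of $W$ extends over the balls by coning. By the Alexander trick, two cones in $B_v$ with the same boundary are isotopic relative to $\partial B_v$. Hence it is enough to isotope $X\cap W$ in $W$ and then to fill each ball with some cone.

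\textbf{The edges.} Around each arc $e\cap W$ choose a thin tube whose end disks lie in $\partial W$, with cylindrical coordinates $(s,r,\theta)\in[0,1]\times[0,r_0]\times S^{n-2}$. The adjacent triangles are given by equations $\theta=\theta_j(s,r)$, $1\leq j\leq 2m(e)$. The $\theta_j$ define a smooth map from a rectangle to the space of configurations of $2m(e)$ distinct points in $S^{n-2}$. Every component of this space contains a configuration that consists of antipodal pairs. We deform the map, relative to a neighborhood of $r=r_0$, until it equals one such configuration for all small $r$. The deformation is induced by an isotopy that preserves $s$ and $r$. Afterwards $X$ consists near $e\cap W$ of the axis and $m(e)$ distinct planes through it. In particular, $X$ is smooth there if $m(e)=1$.

Now mark all arcs $e\cap W$ with $m(e)\neq1$. For every edge with $m(e)$ odd and at least $3$, mark in addition an arc that runs parallel to $e\cap W$ in one of the adjacent triangles and meets $\partial W$ transversally. One sheet of $X$ passes through this parallel arc. Outside the marked arcs $X\cap W$ is a smooth surface. When we blow up the marked arcs, the closure of this surface is smooth and transverse to the meridians. It will be the part of $Z$ over $W$.

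\textbf{The frame.} On each $\partial B_v$ we divide the ends of the marked arcs into pairs. The end of an edge with $m(e)$ odd is paired with the end of its parallel arc. The ends of the edges with $m(e)$ even are paired arbitrarily among themselves, which is possible by \eqref{eq:vertex}.

Any finite configuration in $S^{n-1}$ can be moved to any other of the same size by a smooth isotopy. We can therefore choose new smooth coordinates $x$ near $B_v$ such that $B_v=\{|x|\leq1\}$, paired ends are antipodal, and the marked arcs are radial just outside the ball. Join paired ends by diameters. Let $Q$ be the set of centers of the balls, and let $C_1\subset V_1$ be the strict transform of the union of the marked arcs and the diameters. This is a frame.

The components of $C_1$ that are made of edges with $m(e)$ even form $C^{\mathrm{ev}}$. Its image agrees with $\Gamma(X)$ outside the balls, so the two are homologous. Each remaining component consists of an edge, its parallel arc and two diameters, and is null-homotopic in $V$. These components form $C^{\mathrm{odd}}$.

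\textbf{The vertices.} Fix $v$ and let $P\subset S^{n-1}=\partial B_v$ be the set of marked ends. For $t\geq1$ close to $1$, the part of $Z$ that is already constructed meets $\widetilde S\times\{t\}$ in an admissible curve $\gamma_t$. By the choice of the pairing, $\gamma_1$ satisfies $m(p)\equiv m(-p)\pmod2$.

Let $Z_0$ be the surface that Lemma~\ref{lem:vertex} provides for $\gamma_1$. We extend $\gamma_t$ to a smooth family of admissible curves for $0<t\leq1$ that agrees with the slices of $Z_0$ for small $t$. The trace of this family and the slice of $Z_0$ at $t=0$ extend $Z$ over $B_v$. Doing this for every $v$ results in a good surface with the stated parities.

It remains to check that $X(Z)\cap B_v$ is a cone. Since all $\gamma_t$ are admissible, there is a vector field on $\widetilde S\times(0,1]$ with $t$-component $1$ that is tangent to $Z$ and to each $E_p\times(0,1]$. Its flow descends to a radius-preserving homeomorphism of the punctured ball. This homeomorphism is the identity on the boundary, extends to the center, and takes the straight cone over $X(Z)\cap\partial B_v$ to $X(Z)\cap B_v$.
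\end{proof}

\section{Perturbing frames and surfaces}\label{sec:stable}

\begin{lemma}\label{lem:frame}
Let $V$ be a compact nonsingular algebraic set and let $Z$ be a good surface for a frame $(Q,C_1)$. Suppose that $C_1$ is a disjoint union of closed curves whose images in $H_1(V)$ are algebraic. After an isotopy of $X(Z)$ supported near $C$, we may assume that each of these curves is a nonsingular algebraic subset of $V_1$.
\end{lemma}

\begin{proof}
The kernel of $H_1(V_1)\to H_1(V)$ is generated by lines in the exceptional divisor. Every algebraic class in $H_1(V)$ is the image of an algebraic class in $H_1(V_1)$, as one sees by taking strict transforms. So the given curves have algebraic classes in $V_1$, and Theorem~\ref{thm:curves} applies to each of them.

Close approximations are disjoint, and they are joined to $C_1$ by an isotopy of curves that are transverse to the exceptional divisor. This isotopy extends to a smooth isotopy of $V_1$ that preserves the divisor and hence descends to $V$. Its final map lifts to a diffeomorphism between the blow-ups along the two curves, which respects $D$, $E$ and the meridians. We replace $Z$ by its image.
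\end{proof}

In this situation $M$ is a compact nonsingular algebraic set. The set $C$ is algebraic, because it contains $Q$ and $C\setminus Q$ is Zariski closed in $V\setminus Q$. The map $\pi$ is regular, and it is biregular over $V\setminus C$.

\begin{lemma}\label{lem:stable}
Let $Z\subset M$ be a good surface and let $Z'$ be a smooth surface that is sufficiently close to $Z$. Suppose that $Z'$ contains the special points and the special circles of $Z$, and that it has the same tangent plane as $Z$ at each special point. Then $X(Z')$ is isotopic to $X(Z)$, by an isotopy supported near $X(Z)$.
\end{lemma}

\begin{proof}
We use the homotopy method. Call a vector field on $M$ \emph{allowed} if it is tangent to $D$ and to every meridian. The flow of a compactly supported, time-dependent allowed field preserves each fiber of $\pi$ over $C$. It thus descends to an isotopy of $V$ that fixes $C$.

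In a tubular neighborhood of $Z$, write $Z'$ as the graph of a small normal section $\nu$. Let $Z_\tau$ be the graph of $\tau\nu$, for $0\leq\tau\leq1$. Every $Z_\tau$ satisfies the hypotheses on $Z'$. We need an allowed field $\xi_\tau$ such that $\partial_\tau+\xi_\tau$ is tangent to $\bigcup_\tau Z_\tau\times\{\tau\}$. Local solutions can be glued by a partition of unity, so the problem is local.

A point of $Z$ is ordinary exactly when the allowed fields span the normal space of $Z$ there. This is an open condition. If $Z'$ is close to $Z$, it holds for all $Z_\tau$ outside fixed small neighborhoods of the special points and circles, and it provides the local solutions there.

Near a special point we have $Z_\tau=\{t=F_\tau(u,w),\ z=G_\tau(u,w)\}$. The function $F_\tau$ is close to $u^2-w^2$ and vanishes at the origin together with its first derivatives. Hence $b=\partial_uF_\tau$ and $w$ are coordinates centered at the origin. On the curve $\{b=0\}$ the function $\partial_wF_\tau$ vanishes at $w=0$ and has derivative close to $-2$, so it equals $w$ times a unit. In the ring of smooth functions of $(u,w,\tau)$ we obtain the equality of ideals
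\[
(\partial_uF_\tau,\ w\,\partial_wF_\tau)=(b,\ w^2).
\]
This ideal contains $(b,w)^2$ and therefore $\partial_\tau F_\tau$. So there are smooth functions $a_1$, $a_2$ with
\[
\partial_\tau F_\tau+a_1\partial_uF_\tau+a_2w\,\partial_wF_\tau=0.
\]
Put $a_3=\partial_\tau G_\tau+a_1\partial_uG_\tau+a_2w\,\partial_wG_\tau$. Then $\xi_\tau=a_1\partial_u+a_2w\,\partial_w+a_3\cdot\partial_z$ is allowed and is a local solution.

Near a special circle we use the coordinates $(\rho,\alpha,t)$ given by $(y_1,y_2)=\rho(\cos\alpha,\sin\alpha)$, with $\rho$ of either sign. Since $Z_\tau$ contains the circle $\{\rho=t=0\}$, it has the form $\{t=F_\tau\}$ with $F_\tau=\rho k_\tau(\rho,\alpha)$ and $k_\tau$ close to $\cos\alpha$. The fields $\rho\,\partial_\rho$ and $\partial_\alpha$ are allowed, and
\[
\rho\,\partial_\rho F_\tau=\rho\,(k_\tau+\rho\,\partial_\rho k_\tau),\qquad \partial_\alpha F_\tau=\rho\,\partial_\alpha k_\tau.
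\]
The two cofactors of $\rho$ are close to $\cos\alpha$ and $-\sin\alpha$, so they have no common zero. Hence $\partial_\tau F_\tau=\rho\,\partial_\tau k_\tau$ is a smooth combination of these two derivatives, which again gives a local solution.
\end{proof}

\section{The proof of Theorem~\ref{thm:three}}\label{sec:three}

By Lemma~\ref{lem:necessary} we only have to prove sufficiency. Let $X\subset V$ be Euler, with $[X]$ and $[\Gamma(X)]$ algebraic. By Lemmas~\ref{lem:resolve} and~\ref{lem:frame} we may replace $X$ by $X(Z)$, where $Z$ is good and both $C^{\mathrm{ev}}$ and $C^{\mathrm{odd}}$ are nonsingular algebraic curves. As $Z$ has codimension one, it is the zero set of a smooth section $f$ of a line bundle $L$ on $M$, with $f$ transverse to the zero section.

\begin{lemma}\label{lem:bundle}
The bundle $L$ is isomorphic to an algebraic line bundle.
\end{lemma}

\begin{proof}
A line bundle on a compact nonsingular algebraic set has an algebraic structure if and only if its class $w_1$ is Poincar\'e dual to an algebraic class \cite[Theorem 12.4.6]{BCR}. Let $\ell$ be an algebraic line bundle on $V$ with $w_1(\ell)$ dual to $[X]$. On a loop in $M\setminus(D\cup E)=V\setminus C$, both $w_1(L)$ and $w_1(\pi^*\ell)$ count the intersections with $X$ modulo $2$. Their difference therefore comes from
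\[
H^1\bigl(M,M\setminus(D\cup E)\bigr)\cong H_2(D\cup E),
\]
and is dual to a sum of components of $D$ and components of $E$.

To find the coefficient of a component of $E$, we evaluate on one of its meridians outside $D$. This meridian has intersection number $1$ with that component and misses all others, and $\pi^*\ell$ is trivial on it. So the coefficient is the number of its intersections with $Z$ modulo $2$. By Lemma~\ref{lem:resolve}, the components of $E$ that occur form the preimage of $C^{\mathrm{odd}}$, which is an algebraic set. Each component of $D$ is algebraic, being the preimage of a point. Hence $w_1(L)$ is dual to an algebraic class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
By Lemma~\ref{lem:bundle} we may regard $L$ as an algebraic bundle. Let $s_1,\ldots,s_k$ be regular sections that generate it. The union of the special circles is a nonsingular algebraic curve, since it consists of finitely many meridians. Let $g_1,\ldots,g_l$ generate its ideal. They also generate the ideal of smooth functions that vanish on this curve. Since $f$ vanishes there, we can write
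\[
f=\sum_{i,j}c_{ij}\,g_i\,s_j
\]
with smooth functions $c_{ij}$.

By the Weierstrass theorem we can approximate each $c_{ij}$ by a polynomial. After a small polynomial correction, the approximation has the same $1$-jet as $c_{ij}$ at the finitely many special points. We obtain a regular section $f'$ close to $f$ that vanishes on the special circles and has the same $1$-jet as $f$ at the special points. Its zero set $Z'$ satisfies the hypotheses of Lemma~\ref{lem:stable}, so $X(Z')$ is isotopic to $X$.

Finally, $\pi$ is biregular over $V\setminus C$, so $X(Z')\setminus C$ is Zariski closed in $V\setminus C$. Its union $X(Z')$ with the algebraic set $C$ is an algebraic subset of $V$.
\end{proof}

\section{The proof of Theorem~\ref{thm:main} and its corollaries}\label{sec:main}

We identify $\R^n$ with $S^n\setminus\{\infty\}$ by stereographic projection, which is biregular. Every isotopy of $S^n$ can be made to fix $\infty$ by composing it with a path of rotations, and rotations preserve algebraic sets. For $n=3$, Theorem~\ref{thm:main} and Corollary~\ref{cor:closed} therefore follow from Theorem~\ref{thm:three} with $V=S^3$.

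From now on let $n\geq4$ and let $X\subset\R^n$ be a nonempty compact Euler polyhedron of dimension at most two. We apply Lemma~\ref{lem:resolve} in $\R^n$, and then Lemma~\ref{lem:frame} in $V=S^n$. This allows us to replace $X$ by $X(Z)\subset\R^n$, where $Z$ is good and every connected component of $C_1$ is a nonsingular algebraic curve.

\begin{lemma}\label{lem:model}
There are a compact nonsingular algebraic surface $\Sigma$ and a regular map $\varphi:\Sigma\to M$ such that $\varphi$ is a smooth embedding and $X(\varphi(\Sigma))$ is isotopic to $X$ in $\R^n$.
\end{lemma}

\begin{proof}
We first show that $H_2(M)$ is generated by regular images of compact nonsingular algebraic surfaces. The Mayer--Vietoris sequence of the blow-up shows that
\[
H_2(E)\to H_2(M)\to H_2(V_1)
\]
is exact. The group $H_2(V_1)$ is generated by projective planes in the exceptional divisor. Since $n-1\geq3$, these can be chosen disjoint from $C_1$, and then they lift to $M$.

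A component of $E$ is the projectivized normal bundle of an algebraic circle $c\subset C_1$. This bundle has rank at least three, so it has two pointwise independent sections, which we can take to be regular by approximation. They define a regular map $c\times\RP^1\to E$. By the Leray--Hirsch theorem, this map and a projective plane in a meridian generate the second homology of the component. This proves the claim about $H_2(M)$.

The bordism class of a map from a closed surface to $M$ is determined by its homology class and by the parity of the Euler characteristic of the surface. The parity can be changed by adding a constant map from $\RP^2$. So the inclusion $j_0:Z\to M$ is bordant to a regular map.

To control the tangent planes at the special points $x_1,\ldots,x_r$ we add parameters. (If $r=0$, we apply Theorem~\ref{thm:maps} to $j_0$ itself.) Let $\mathcal G$ be the bundle of tangent $2$-planes of $M$ and let $k=\dim\mathcal G^r$. Using motions supported in charts around the $x_i$, extend $j_0$ to a smooth family of maps $j_a:Z\to M$, $a\in\R^k$, such that
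\begin{equation}\label{eq:jets}
a\longmapsto\bigl(j_a(x_i),\,dj_a(T_{x_i}Z)\bigr)_{i=1}^r\in\mathcal G^r
\end{equation}
is a local diffeomorphism at $0$. Choose a smooth map $\kappa:S^k\to\R^k$ that sends a point $\lambda_0$ to $0$ and is a local diffeomorphism there. The map
\[
Z\times S^k\to M\times S^k,\qquad(x,\lambda)\mapsto(j_{\kappa(\lambda)}(x),\lambda)
\]
is homotopic to $j_0\times\mathrm{id}$, so Theorem~\ref{thm:maps} applies to it. We obtain a diffeomorphism $\sigma:Z\times S^k\to N'$ and a regular map $(\varphi,\psi):N'\to M\times S^k$. The map $(x,\lambda)\mapsto(x,\psi\sigma(x,\lambda))$ is a diffeomorphism close to the identity. After composing $\sigma$ with its inverse, we have $\psi\sigma(x,\lambda)=\lambda$.

The family $\varphi\sigma(\cdot,\lambda)$ is close to the family $j_{\kappa(\lambda)}$. Since \eqref{eq:jets} is a local diffeomorphism, there is a $\lambda$ close to $\lambda_0$ for which $\varphi\sigma(\cdot,\lambda)$ fixes each $x_i$ and each plane $T_{x_i}Z$. Let $\Sigma=\psi^{-1}(\lambda)$. Then $\varphi(\Sigma)$ satisfies the hypotheses of Lemma~\ref{lem:stable}, as there are no special circles for $n\geq4$.
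\end{proof}

The image of a regular map need not be algebraic. We deal with this by an algebraic blow-down as in \cite{AKbook}, followed by a generic projection as in \cite{nash}.

\begin{lemma}\label{lem:finite}
The set $X$ is isotopic to a compact semialgebraic set $X'\subset\R^n$ such that $X'\cup F$ is algebraic for some finite set $F$.
\end{lemma}

\begin{proof}
We may replace $X$ by $X(\varphi(\Sigma))$. By resolution of singularities, $\Sigma$ is the real locus of a smooth projective variety. Sending a line to the orthogonal projection onto it embeds a real projective space as an algebraic subset of a unit sphere. So we may assume that $\Sigma$ is an algebraic subset of $S^{N-1}\subset\R^N$.

Let $g=\pi\circ\varphi$ and let $h\geq0$ be a polynomial on $\R^n$ with zero set $C$. For a positive integer $d$ put
\[
Y=\bigl\{\bigl(g(s),\,h(g(s))^d\,s\bigr):s\in\Sigma\bigr\}\cup(C\times\{0\})\subset\R^n\times\R^N.
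\]
Where $h(x)\neq0$, this set is given by $y/h(x)^d\in\Sigma$ and $g(y/h(x)^d)=x$, so it is Zariski closed there. Thus $Y\cup\{h=0\}$ is algebraic. Its intersection with $\{|y|^2=h(x)^{2d}\}$ is $Y$, so $Y$ is algebraic, too.

Extend $\varphi^{-1}:\varphi(\Sigma)\to\R^N$ to a smooth map $\zeta:M\to\R^N$ that vanishes near $\infty$. Let $\eta:\R^n\to\R^N$ be equal to $h^d\cdot(\zeta\circ\pi^{-1})$ outside $C$ and to $0$ on $C$. Then $Y$ is the graph of $\eta|_X$. By the \L ojasiewicz inequality \cite[Proposition 2.6.4]{BCR}, the derivative of $\pi^{-1}$ is bounded on bounded sets by a constant times a power of $1/h$. For large $d$ the map $\eta$ is therefore of class $C^1$, and it has compact support.

For a linear map $\Lambda:\R^N\to\R^n$ let $p_\Lambda(x,y)=x+\Lambda y$. If $\Lambda$ is small, then $\mathrm{id}+\tau\Lambda\eta$, $0\leq\tau\leq1$, is an isotopy of $\R^n$ that takes $X$ to $X'=p_\Lambda(Y)$.

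Let $Y_{\mathbb C}$ be the complexification of $Y$. It has complex dimension at most two. For generic $\Lambda$, the center of the projection $p_\Lambda$ misses the points at infinity of $Y_{\mathbb C}$. Then $p_\Lambda$ is finite on $Y_{\mathbb C}$, and $p_\Lambda(Y_{\mathbb C})\cap\R^n$ is a real algebraic set. It consists of $X'$ and the images of those non-real points $(x,y)\in Y_{\mathbb C}$ that satisfy
\begin{equation}\label{eq:imag}
\operatorname{Im}x+\Lambda\operatorname{Im}y=0.
\end{equation}
For a fixed non-real point, the set of $\Lambda$ that satisfy \eqref{eq:imag} is empty or an affine subspace of codimension $n$. Since $Y_{\mathbb C}$ has real dimension at most $4\leq n$, a count of semialgebraic dimensions shows that for generic $\Lambda$ only finitely many non-real points satisfy \eqref{eq:imag}. We choose $\Lambda$ small and generic.
\end{proof}

\begin{lemma}\label{lem:remove}
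Let $S\subset\R^n$ be a closed semialgebraic set of dimension at most $n-2$. If $S\cup F$ is algebraic for some finite set $F$, then $S$ is isotopic to an algebraic set.
\end{lemma}

\begin{proof}
We may assume that $F$ is disjoint from $S$. The asymptotic directions of $S$ and the directions of the lines that join $F$ to $S$ form a subset of $\RP^{n-1}$ of dimension at most $n-2$. Choose affine coordinates $(x,s)\in\R^{n-1}\times\R$ such that the $s$-direction is not in this subset and $s\neq0$ on $F$. Then the projection of $S$ to $\R^{n-1}$ is closed and disjoint from the projection of $F$.

Let $q\geq0$ be a polynomial in $x$ whose zero set is the projection of $F$. The set
\[
\{(x,s):(x,q(x)s)\in S\cup F\}=\{(x,s/q(x)):(x,s)\in S\}
\]
is algebraic. Let $\tilde q$ be a positive continuous function on $\R^{n-1}$ that agrees with $q$ on the projection of $S$. The isotopy $(x,s)\mapsto(x,\tilde q(x)^{-\tau}s)$, $0\leq\tau\leq1$, takes $S$ to this set.
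\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity is Lemma~\ref{lem:necessary}. Sufficiency for $n=3$ was shown at the beginning of this section. For $n\geq4$ it follows from Lemmas~\ref{lem:finite} and~\ref{lem:remove}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
If $Y\subset\R^n$ is algebraic, then so is $Y\cup\{\infty\}\subset S^n$, which gives necessity. For sufficiency it remains to consider $n\geq4$. Choose a point $o\in S^n$ outside $X\cup\{\infty\}$ and apply Theorem~\ref{thm:main} in $S^n\setminus\{o\}\cong\R^n$. This gives an isotopy of $S^n$ that takes $X\cup\{\infty\}$ to a set whose union with $\{o\}$ is algebraic. Compose it with a path of rotations so that it fixes $\infty$. It then takes $X$ to a closed semialgebraic subset of $\R^n$ that becomes algebraic after adding one point. Now apply Lemma~\ref{lem:remove}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:germ}]
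Let $X$ be the infinite cone over $G$. Then $X\cup\{\infty\}$ is the suspension of $G$. Its links at the two poles are copies of $G$, and along the ray through a vertex of valence $j$ they have Euler characteristic $2-j$. The conditions are thus necessary by Sullivan's theorem and sufficient by Corollary~\ref{cor:closed}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:analytic}]
By \cite{loj}, a homeomorphism of $\R^n$ maps the analytic set onto a polyhedron. Sullivan's theorem holds for real analytic sets \cite{sullivan}, so this polyhedron is Euler and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
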